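\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\rF}{{\mathrm F}}
\newcommand{\rH}{{\mathrm H}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cris}{\textnormal{cris}}
\newcommand{\dR}{\textnormal{dR}}
\newcommand{\et}{\textnormal{\'et}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Min}{Min}
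\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Fontaine--Messing theory over complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the comparison of torsion \'etale, crystalline, de Rham and Hodge cohomology in degrees $\le p-2$ does not require a smooth base. It holds for smooth proper schemes over any $p$-torsion free complete local complete intersection $(R,\fm)$ with perfect residue field of odd characteristic $p$, provided that $p\notin\fm^2$ and $\Spec R[\frac1p]$ is connected. These rings include all singular hypersurface domains, and their points of characteristic $0$ may all be arbitrarily ramified. The theorem fails if one drops the complete intersection hypothesis, the condition $p\notin\fm^2$, or connectedness.
\end{abstract}

\maketitle

\section{Introduction}

Fix a perfect field $k$ of odd characteristic $p$, and put $W=W(k)$. This paper extends Fontaine--Messing theory to singular base rings.

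\subsection{Fontaine--Messing theory over a smooth base}

For $R=W$ the following theorem is due to Fontaine--Messing \cite{FM} and Kato \cite{Ka}. Faltings \cite{Fa1} treated smooth $W$-schemes, under a projectivity or dimension hypothesis. The form below is a consequence of the work of Liu--Moon--Patel \cite[Thm.~1.5]{LMP}.

\begin{theorem}\label{thm-classical}
Let $X$ be smooth and proper over $R=W[\![x_1,\dots,x_m]\!]$, and let $\bar\eta$ be a geometric point of $\Spec R[\frac1p]$. If $i\le p-2$, then $\rH^i_\cris(X_n/R_n)$ is a Fontaine--Laffaille module, and as an $R$-module it is isomorphic to $\rH^i_\et(X_{\bar\eta},\Z/p^n)\otimes_{\Z_p}R$.
\end{theorem}

Now let $Y$ be smooth and proper over $\cO_K$, where $K/W[\frac1p]$ is totally ramified of degree $e$. Following \cite{LMP}, we say that $Y$ has \emph{no defect} in degree $i$ if
\[
\rH^i_\et(Y_{\overline K},\Z/p^n)\otimes_{\Z_p}W\cong\rH^i_\cris(Y_k/W_n)\quad\text{for all }n .
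\]
This holds when $ei<p-1$ (\cite{Ca}, \cite{LL1}, \cite{Mi}). It can fail already for $i=1$ and $e=p-1$ (\cite[\S2]{BMS}, \cite{LL2}). In \cite[Question~1.7]{LMP} it is asked which conditions exclude a defect when $i<p-1$ and $e$ is large. The condition found there is that $Y$ comes from a family over $W[\![t]\!]$.

\subsection{The main results}

\begin{defn}\label{def-uci}
An \emph{unramified complete intersection} is a complete noetherian local ring $(R,\fm)$ with residue field $k$ which is $p$-torsion free, is a complete intersection, and satisfies $p\notin\fm^2$.
\end{defn}

Equivalently,
\[
R=A/(F_1,\dots,F_c),\qquad A=W[\![x_1,\dots,x_m]\!],
\]
where $p,F_1,\dots,F_c$ is a regular sequence and $F_j(0)\in p^2W$. To obtain such a presentation, choose the $x_j$ so that $p,x_1,\dots,x_m$ is a basis of $\fm/\fm^2$. The regular rings in this class are exactly those of Theorem~\ref{thm-classical}. Let $D$ be the $p$-completed divided power envelope of $A\to R$.

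\begin{theorem}\label{thm-main}
Let $R$ be an unramified complete intersection such that $\Spec R[\frac1p]$ is connected, and let $\bar\eta$ be a geometric point of $\Spec R[\frac1p]$. Let $X$ be a smooth proper scheme over $R$. For $i\le p-2$ and $n\ge1$, put $T=\rH^i_\et(X_{\bar\eta},\Z/p^n)$.
\begin{enumerate}
\item With its filtration and divided Frobenii, $\rH^i_\cris(X_n/D_n)$ is a Fontaine--Laffaille module in the sense of Definition~\ref{def-FL}.
\item Each $\rH^i(X_n,\Omega^{\ge r}_{X_n/R_n})$ maps isomorphically onto a direct summand of $\rH^i_\dR(X_n/R_n)$. The graded pieces are the modules $\rH^{i-r}(X_n,\Omega^r_{X_n/R_n})$, and these are direct sums of modules of the form $R/p^a$.
\item There are isomorphisms
\[
\rH^i_\cris(X_k/W_n)\cong T\otimes_{\Z_p}W,\qquad \rH^i_\dR(X_n/R_n)\cong T\otimes_{\Z_p}R
\]
of $W$-modules and $R$-modules respectively.
\end{enumerate}
\end{theorem}

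The connectedness hypothesis holds if $R$ is a domain. It also holds if $R/p$ is reduced, since every idempotent of $R[\frac1p]$ then lies in $R$. There is no bound on the multiplicity of $R$, and $R/p$ may be nowhere reduced. For example, $R$ can be $W[x]/(x^e-p^2)$ for any odd $e$, and then every point of $R$ in characteristic $0$ has ramification index divisible by $e$.

\begin{theorem}[see \S\ref{subsec-examples}]\label{thm-sharp}
For $k=\overline{\mathbb F}_p$, Theorem~\ref{thm-main}(3) becomes false, with $i=n=1$, if any one of the following hypotheses is removed:
\begin{enumerate}
\item[(a)] $p\notin\fm^2$;
\item[(b)] $\Spec R[\frac1p]$ is connected;
\item[(c)] $R$ is a complete intersection.
\end{enumerate}
In case (c) there is a counterexample in which $R$ is a Cohen--Macaulay domain.
\end{theorem}

\subsection{Historical remarks and our strategy}

The arguments of \cite{Fa1} and \cite{LMP} use a lift of Frobenius on the base. In \cite{LMP} one also specializes to points of the base with values in rings of Witt vectors. A ring $R$ as in Theorem~\ref{thm-main} need have neither. The results of \cite{Ca}, \cite{LL1} and \cite{Mi} require a point of small ramification. The comparison theorem of \cite{Fa2} allows any ramification, but assumes that Hodge cohomology is torsion free. Without such hypotheses, \cite{BMS} gives an inequality of lengths.

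Our starting point is that $R$ always has an unramified point \emph{modulo $p^2$}, namely the origin. Consider the space of all points modulo $p^2$,
\[
\cU=\{a : |F_j(a)|\le|p|^2\text{ for all }j\},
\]
inside the open unit polydisc. Since $R$ is a complete intersection, $\cU$ is finite and flat over a polydisc. Hence the origin is connected inside $\cU$ to the generic fiber of $R$.

The scheme $X$ does not extend over $\cU$, but its divided Frobenii modulo $p$ do. We use them to study a continuous function on a finite cover of $\cU$, which measures how divisible the differentials of the crystalline complex are. Frobenius forces this function to omit all values between $\frac{p-2}{p-1}$ and $1$. It equals $1$ at the origin, so it equals $1$ everywhere. An integrality argument turns this into the vanishing of the differentials modulo $p$, and an induction treats higher powers of $p$.

Several ingredients come from earlier work. The fact that divided Frobenii modulo $p$ see only a lifting modulo $p^2$ goes back to \cite{FM} and \cite{DI}. The comparison of Fitting ideals with their Frobenius twists, and the use of filtered free complexes, follow Faltings (\cite[Thm.~2.1]{Fa1}, \cite{Fa2}). Lemma~\ref{lem-height} is an estimate of the kind used in \cite{Mi} and \cite{LL2}. Approximate points and connected components of tubes were used in ramification theory by Fontaine \cite{Fo} and Abbes--Saito \cite{AS}. Our counterexamples adapt the construction of \cite[\S2.1]{BMS} and \cite{LL2}.

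\subsection{Applications}

The first application addresses \cite[Question~1.7]{LMP}.

\begin{corollary}\label{cor-defect}
Let $Y$ be smooth and proper over $\cO_K$, with $e$ arbitrary. Suppose $Y\cong X\times_R\cO_K$ for some $R$ and $X$ as in Theorem~\ref{thm-main} and some local $W$-algebra map $R\to\cO_K$. Then $Y$ has no defect in degrees $i\le p-2$. Moreover, the crystalline cohomology $\rH^i_\cris(Y_n/S_n)$ over Breuil's ring $S$ is a Breuil module, and its associated Galois representation is $\rH^i_\et(Y_{\overline K},\Z/p^n)(i)$.
\end{corollary}

The second assertion answers a question of Breuil \cite[Question~4.1]{Br} for these schemes. The criterion is sufficient; we do not claim that it is necessary. For hypersurfaces it takes an unexpected form: a defect can occur only if the base is regular.

\begin{corollary}\label{cor-hyp}
Let $R=W[\![x_1,\dots,x_m]\!]/(F)$ be a domain of characteristic $0$ which is not regular. Then Theorem~\ref{thm-main} holds over $R$. In particular, if $Y/\cO_K$ has a defect in some degree $\le p-2$, then $Y$ has no smooth proper model over any order $W[\alpha]\subsetneq\cO_K$.
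\end{corollary}

Finally, we extend a consequence of Raynaud's theorem for $e<p-1$ \cite{Ra}.

\begin{corollary}\label{cor-sections}
Let $R$ be as in Theorem~\ref{thm-main}, and let $G$ be a finite flat commutative group scheme over $R$. Then $G(R)\to G(k)$ is injective.
\end{corollary}

\subsection{Outline}

In \S\ref{sec-linear} we prove that a filtered map over $D$ which is compatible with Frobenius can be diagonalized. This is the main step. In \S\ref{sec-cris} we apply it to crystalline cohomology and obtain Theorem~\ref{thm-main}(1) and (2). Part (3) is proved in \S\ref{sec-etale}. The corollaries and Theorem~\ref{thm-sharp} are proved in \S\ref{sec-app}.

\subsection{Notations}

A subscript $n$ on a ring or scheme denotes reduction modulo $p^n$. For a matrix $h$, the ideal generated by its $s\times s$ minors is $\Min_s(h)$. Divided powers are written $\gamma_j$, and analytic spaces are those of Berkovich. For a complete algebraically closed field $C\supset W$, we fix $\varpi\in\cO_C^\flat$ with $\varpi^\sharp=-p$, and normalize valuations by $v(p)=v(\varpi)=1$.

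In \S\S\ref{sec-linear}--\ref{sec-etale}, the ring $R=A/I$ is as in Theorem~\ref{thm-main}, with $I=(F_1,\dots,F_c)$ as above.

\section{Filtered modules over the divided power envelope}\label{sec-linear}

\subsection{The ring $D$}

Extend the Frobenius of $W$ to $A$ and $D$ by $\varphi(x_j)=x_j^p$. Let $\rF^rD$ be the $p$-completed divided power filtration, with $\rF^rD=D$ for $r\le0$.

Since $p,F_1,\dots,F_c$ is a regular sequence, $D$ is $p$-torsion free, $\gr^rD$ is a free $R$-module, and $D/\rF^pD=A/I^p$. The kernel of $D_1\to R_1$ is a nil ideal, so $D$ is local. We write $\fm_D$ for its maximal ideal. For $0\le r\le p-1$ we have $\varphi(\rF^rD)\subset p^rD$, and we put $\varphi_r=p^{-r}\varphi$ on $\rF^rD$.

\begin{lemma}\label{lem-unram}
For $1\le r\le p-1$ we have $\varphi_r(\rF^rD)\subset\fm_D$.
\end{lemma}

\begin{proof}
The map $x_j\mapsto0$ extends to a $\varphi$-equivariant map $D\to W$ which sends $I$ into $p^2W$. Since $\gamma_j(p^2)\in p^{j+1}W$ for $j\ge1$, it sends $\rF^rD$ into $p^{r+1}W$.
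\end{proof}

A \emph{filtered free module} is a finite free $D$-module with a basis $(e_\alpha)$ and weights $0\le w_\alpha\le p-1$, filtered by
\[
\rF^r=\bigoplus_\alpha\rF^{r-w_\alpha}D\cdot e_\alpha .
\]
Such a basis is called \emph{adapted}. In adapted bases, a filtered map is a matrix $h$ with $h_{\beta\alpha}\in\rF^{w_\alpha-w_\beta}D$. Define a matrix $\wt h$ over $D$ by
\begin{equation}\label{eq-tilde}
\wt h_{\beta\alpha}=p^{w_\beta-w_\alpha}\varphi(h_{\beta\alpha}).
\end{equation}
The operation $h\mapsto\wt h$ respects composition. So the ideals $\Min_s(\wt h)$ do not depend on the adapted bases.

\begin{defn}\label{def-FL}
A \emph{Fontaine--Laffaille module} is a finite direct sum $H=\bigoplus_\alpha(D/p^{a_\alpha})e_\alpha$, filtered as above by weights $0\le w_\alpha\le p-2$, together with $\varphi$-semilinear maps $\varphi_r\colon\rF^rH\to H$ for $0\le r\le p-1$, such that:
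\begin{enumerate}
\item $\varphi_r=p\varphi_{r+1}$ on $\rF^{r+1}H$, and $\varphi_{r+s}(ay)=\varphi_r(a)\varphi_s(y)$ for $a\in\rF^rD$ and $y\in\rF^sH$;
\item the elements $\varphi_{w_\alpha}(e_\alpha)$ generate $H$.
\end{enumerate}
\end{defn}

The modules coming from geometry also carry the Gauss--Manin connection. It plays no role in our proofs, so we omit it.

\subsection{Points modulo $p^2$}

Let $\mathbb B^m$ be the open unit polydisc over $W[\frac1p]$. Put
\begin{gather*}
\cU=\{a\in\mathbb B^m:|F_j(a)|\le|p|^2\text{ for all }j\},\\
\cU'=\{s\in\mathbb B^m:(s_1^p,\dots,s_m^p)\in\cU\}.
\end{gather*}
Both spaces contain the origin.

\begin{proposition}\label{prop-connected}
The spaces $\cU$ and $\cU'$ are connected.
\end{proposition}

\begin{proof}
We first show that $\mathcal Z=\{F_1=\dots=F_c=0\}\subset\cU$ is connected. The normalization of an irreducible component of $\Spec R$ is the spectrum of a normal complete local domain. Its analytic generic fiber is connected, because the power-bounded functions on it are the elements of that domain \cite[Thm.~7.4.1]{dJ}. The images of these generic fibers cover $\mathcal Z$. Two of them meet whenever the corresponding components meet in $\Spec R[\frac1p]$, since closed points of $\Spec R[\frac1p]$ are points of $\mathcal Z$. As $\Spec R[\frac1p]$ is connected, so is $\mathcal Z$.

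Complete $p,F_1,\dots,F_c$ to a system of parameters $p,F_1,\dots,F_m$ of $A$. Then $A$ is finite and flat over $W[\![F_1,\dots,F_m]\!]$. Thus $\cU$ is finite and flat over the connected space
\[
\{t\in\mathbb B^m:|t_1|,\dots,|t_c|\le|p|^2\}.
\]
A finite flat map is open and closed, so every connected component of $\cU$ surjects onto this space. Hence every component meets $\mathcal Z$, and $\cU$ is connected.

In the same way, every component of $\cU'$ surjects onto $\cU$. The fiber over the origin is a single point, so $\cU'$ is connected.
\end{proof}

We now describe these points in characteristic $p$. Let $f_j,g_j\in A_1$ be the reductions of $F_j$ and of $(\varphi(F_j)-F_j^p)/p$. Both have constant term zero. Define
\[
B=A_1[\![u,z_1,\dots,z_c]\!]\big/(f_j-uz_j,\ z_j^p-g_j)_{1\le j\le c}.
\]
The ring $B/u=R_1[z]/(z_j^p-g_j)$ is free over $R_1$ on the monomials in $z$ with all exponents $<p$. It has dimension $m-c$, so $u$ and the $2c$ defining equations form a regular sequence. In particular $u$ is a nonzerodivisor in $B$.

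\begin{lemma}\label{lem-points}
Let $C\supset W$ be complete and algebraically closed. Let $s^\flat$ be an $m$-tuple in the maximal ideal of $\cO_C^\flat$, and put $s=(s^\flat)^\sharp$ and $a^\flat=(s^\flat)^p$. Then $s\in\cU'$ if and only if
\[
f_j(a^\flat)\in\varpi\cO_C^\flat\quad\text{and}\quad\big(f_j(a^\flat)/\varpi\big)^p\equiv g_j(a^\flat)\bmod\varpi^p
\]
for all $j$. In that case $x\mapsto a^\flat$, $u\mapsto\varpi$, $z_j\mapsto f_j(a^\flat)/\varpi$ defines a map $B\to\cO_C^\flat/\varpi^p$.
\end{lemma}

\begin{proof}
The map $A\to W(\cO_C^\flat)$ given by $x\mapsto[a^\flat]$ commutes with $\varphi$. So the first two Witt components of the image of $F_j$ are $f_j(a^\flat)$ and $g_j(a^\flat)$. Applying $\theta\colon W(\cO_C^\flat)\to\cO_C$ gives
\[
F_j(s^p)\equiv f_j(a^\flat)^\sharp+p\,\big(g_j(a^\flat)^{1/p}\big)^\sharp\pmod{p^2}.
\]
The equivalence follows from $\varpi^\sharp=-p$ and $\cO_C^\flat/\varpi=\cO_C/p$. The last assertion is then clear.
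\end{proof}

\subsection{A structure theorem}

\begin{proposition}\label{prop-key}
Let $h_1,\dots,h_l\in D$, with $h_\nu\in\rF^{r_\nu}D$ and $0\le r_\nu\le p-2$. Suppose that the ideal
\[
\mathfrak a=\big(p,\varphi_{r_1}(h_1),\dots,\varphi_{r_l}(h_l)\big)
\]
is proper and contains every $h_\nu$. Then $\mathfrak a=pD$.
\end{proposition}

\begin{proof}
\emph{Step 1: passage to $B$.} Consider the ring map
\[
D\longrightarrow D/(p,\rF^pD)=A_1/(f_1,\dots,f_c)^p\longrightarrow B/u^p .
\]
It sends $F_j$ to $uz_j$. Since $F_j^p/p\in\rF^pD$, it sends $\varphi_1(F_j)$ to $g_j=z_j^p$.

Write $h_\nu\equiv Q_\nu(F_1,\dots,F_c)\bmod\rF^pD$, where $Q_\nu$ is a homogeneous polynomial of degree $r_\nu$ over $A$, and put $b_\nu=Q_\nu(z)\in B$. Because $r_\nu\le p-2$, we have $\varphi_{r_\nu}(\rF^{r_\nu+1}D)\subset pD$. Thus $h_\nu$ maps to $u^{r_\nu}b_\nu$, and $\varphi_{r_\nu}(h_\nu)$ maps to $b_\nu^p$. The hypothesis $h_\nu\in\mathfrak a$ gives
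\begin{equation}\label{eq-relation}
u^{p-2}b_\nu\in(u^p,b_1^p,\dots,b_l^p)B\qquad\text{for all }\nu .
\end{equation}

\emph{Step 2: a function on $\cU'$.} Let $q_\nu\in A_1$ lift the image of $\varphi_{r_\nu}(h_\nu)$ in $A_1/(f_1,\dots,f_c)^p$. It has constant term zero, as $\mathfrak a$ is proper. Choose $G_\nu\in A$ with constant term zero whose coefficients lift the $p$-th roots of the coefficients of $q_\nu$. The function
\[
\mu(s)=\min\big(1,v(G_1(s)),\dots,v(G_l(s))\big)
\]
is continuous on $\cU'$, and $\mu(0)=1$.

Represent a point of $\cU'$ by a tuple $s$ over some $C$, and choose $s^\flat$ with $(s^\flat)^\sharp=s$. Let $b'_\nu\in\cO_C^\flat$ lift the image of $b_\nu$ under the map of Lemma~\ref{lem-points}. Then
\[
(b'_\nu)^p\equiv q_\nu(a^\flat)=G_\nu(s^\flat)^p\bmod\varpi^p ,
\]
so $\mu(s)=\min(1,v(b'_1),\dots,v(b'_l))$. If $\mu(s)<1$, then \eqref{eq-relation} gives $p-2+\mu(s)\ge p\mu(s)$. Hence $\mu$ takes no value in the open interval $(\frac{p-2}{p-1},1)$. By Proposition~\ref{prop-connected}, $\mu$ is identically $1$.

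\emph{Step 3: each $b_\nu/u$ is integral over $B$.} Suppose not. Then the blow-up of $\Spec B$ along $(u,b_\nu)$ is not equal to its chart $\Spec B[b_\nu/u]$, because a proper affine morphism is finite. So it has a closed point at which $u/b_\nu$ vanishes.

The element $u$ is a nonzerodivisor in the completed local ring at this point. Hence that ring has a one-dimensional quotient domain in which $u\ne0$. Normalizing it, we get a local map from $B$ to a discrete valuation ring finite over $k[\![u]\!]$, in which $v(b_\nu)<v(u)$. Embed this ring in some $\cO_C^\flat$ over $k$, with $u\mapsto\varpi$. Let $a^\flat$ be the image of $x$ and $s^\flat$ its $p$-th root. By the equations defining $B$ and Lemma~\ref{lem-points}, we obtain a point $s\in\cU'$. It satisfies $\mu(s)<1$, contradicting Step~2.

\emph{Step 4: conclusion.} The ring $B'=B[b_1/u,\dots,b_l/u]\subset B[\frac1u]$ is finite over $B$. Dividing \eqref{eq-relation} by $u^{p-1}$ shows that $b_\nu/u\in uB'$. Thus $B'=B+uB'$, and $B'=B$ by Nakayama's lemma.

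It follows that $Q_\nu(z)=0$ in $B/u$. Since $\deg Q_\nu<p$, all coefficients of $Q_\nu$ vanish in $R_1$. Therefore $h_\nu\in p\rF^{r_\nu}D+\rF^{r_\nu+1}D$, and $\varphi_{r_\nu}(h_\nu)\in pD$.
\end{proof}

We will use the following elementary identity several times. If $h_0$ is a diagonal $r\times r$ matrix whose diagonal entries are powers of $p$ dividing $p^n$, then
\begin{equation}\label{eq-minors}
\Min_{r+1}(h_0\oplus p^nh')=p^n\det(h_0)\Min_1(h').
\end{equation}

\begin{theorem}\label{thm-diagonal}
Let $h$ be a filtered map of filtered free modules whose source has weights $\le p-2$. Suppose that $\Min_s(h)\subset\Min_s(\wt h)$ for all $s$. Then there are adapted bases $(e_\alpha)$ and $(e'_\beta)$, and an integer $r$, such that:
\begin{enumerate}
\item for $\alpha\le r$, we have $h(e_\alpha)=p^{a_\alpha}e'_\alpha$, where $e_\alpha$ and $e'_\alpha$ have the same weight;
\item for $\alpha>r$, we have $h(e_\alpha)=0$.
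\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $h=h_0\oplus p^nh'$ in some adapted bases, where $h'$ is filtered, and $h_0$ is as in \eqref{eq-minors} and matches vectors of equal weight. We start with $n=0$ and $h_0$ empty. Then $\wt h=h_0\oplus p^n\wt{h'}$. As $D$ is $p$-torsion free, \eqref{eq-minors} gives
\[
\Min_1(h')\subset\Min_1(\wt{h'}).
\]

Suppose first that some $h'_{\beta\alpha}$ with $w_\alpha=w_\beta$ is a unit. Replace $e'_\beta$ by $h'(e_\alpha)$. Then replace every other $e_{\alpha'}$ in the source of $h'$ by $e_{\alpha'}-h'_{\beta\alpha'}e_\alpha$. The new bases are adapted, and $h_0$ gains one entry $p^n$.

Otherwise, apply Proposition~\ref{prop-key} to the entries $h'_{\beta\alpha}$ with $w_\alpha\ge w_\beta$, taking $r_\nu=w_\alpha-w_\beta$. The ideal $\mathfrak a$ is proper by Lemma~\ref{lem-unram}. The remaining entries of $\wt{h'}$ are divisible by $p$, so $\mathfrak a$ contains $\Min_1(\wt{h'})$, and hence $\Min_1(h')$. We conclude that $h'$ is divisible by $p$. Since each $D/\rF^rD$ is $p$-torsion free, $h'/p$ is filtered. So we may increase $n$ by $1$.

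The first case occurs finitely often. After that the bases no longer change, and the remaining block is divisible by every power of $p$. Hence it is zero.
\end{proof}

\section{Fontaine--Laffaille data on crystalline cohomology}\label{sec-cris}

From now until \S\ref{sec-app}, $X$ is a smooth proper scheme over $R$.

\subsection{A filtered free model}

We use the standard \v Cech--de Rham complex (\cite[\S7]{BO}, \cite{Ka}). Choose a finite affine cover of $X$, and a closed immersion of each member into an affine space over $R$. Each intersection $U_\sigma$ is closed in the product of the corresponding affine spaces. Let $E_\sigma$ be the $p$-completed divided power envelope of the resulting surjection $A[\underline t]\to\cO(U_\sigma)$. It has a Frobenius with $\varphi(t_j)=t_j^p$.

Let $\cC$ be the total complex of the de Rham complexes $E_\sigma\otimes\Omega^\bullet_{A[\underline t]/A}$, filtered by $\rF^{r-q}E_\sigma\otimes\Omega^q$. Then $\rF^r\cC/p^n$ computes $R\Gamma_\cris(X_n/D_n,J^{[r]})$. For $r\le p-1$ we have $\varphi(\rF^r\cC)\subset p^r\cC$, which defines the divided Frobenii $\varphi_r$.

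As a filtered ring, $E_\sigma$ is the completed divided power algebra of a finite projective module over a smooth lift of $U_\sigma$ to $D$. Hence $\cC$ is $p$-torsion free and $\cC/p^n$ is flat over $D_n$. The reduction $\overline\cC=\cC\otimes_Dk$ is the analogous complex for $X_k/k$. It computes $R\Gamma_\dR(X_k)$, and $\gr^w\overline\cC$ computes $R\Gamma(X_k,\Omega^w)[-w]$.

\begin{lemma}\label{lem-model}
There are a bounded complex $(M,d)$ of filtered free $D$-modules and a map $\iota\colon M\to\cC$ with the following properties.
\begin{enumerate}
\item For $r\le p-1$, the map $\iota$ induces a quasi-isomorphism $\rF^rM\to\rF^r\cC$.
\item For $j\le p-1$, the basis vectors of weight $w$ in $M^j$ map to a basis of $\rH^j(\gr^w\overline\cC)$. In particular $M^j$ has weights $\le j$.
\item For $j\le p-2$, the entries of $d^j$ between vectors of equal weight lie in $\fm_D$.
\item The complex $M\otimes_DR$ has a filtration which represents the Hodge filtration on $R\Gamma_\dR(X/R)$, and which is given by the weights in degrees $\le p-1$.
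\end{enumerate}
\end{lemma}

\begin{proof}
The Frobenius of $D_1$ factors through $R_1$. By the Cartier isomorphism, $\cC/p$ has a finite filtration with graded pieces $R\Gamma(X_1,\Omega^q)\otimes^{\mathbb L}_{R_1,\varphi}D_1[-q]$. So $\cC/p$ is perfect. Since $\cC$ is $p$-complete, it is perfect over $D$.

Put $D'=A/I^p$, and let $\cC'$ be the $p$-completion of $\cC\otimes_DD'$. The Rees algebra $\bigoplus_{r\in\Z}\rF^rD'\,t^{-r}$ is noetherian, has a unique maximal homogeneous ideal, and surjects onto $R[t]$ with nilpotent kernel. By the filtered Poincar\'e lemma on each $U_\sigma$, the derived base change to $R[t]$ of the Rees complex of $\cC'$ is the Rees complex of $R\Gamma_\dR(X/R)$. The latter is perfect, and hence so is the former.

A minimal graded free resolution now gives a bounded filtered free complex $M'$ over $D'$, with weights $\ge0$, and a filtered quasi-isomorphism $\iota'\colon M'\to\cC'$. By minimality, $\gr(M'\otimes k)$ has zero differential.

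Let $N\to\cC$ be a minimal finite free complex representing $\cC$ over $D$. Forgetting filtrations, $M'$ is the direct sum of $N\otimes_DD'$ and of complexes $D'\xrightarrow{1}D'$, compatibly up to homotopy with the maps to $\cC'$. Lifting these summands and the homotopy, we obtain a quasi-isomorphism $\iota\colon M\to\cC$ which lifts $\iota'$. Lift the bases too, and replace each weight $w$ by $\min(w,p-1)$. This changes no weight in degrees $\le p-1$.

For $r\le p$, the submodules $\rF^rD$ and $\rF^r\cC$ are the inverse images of $\rF^rD'$ and $\rF^r\cC'$. So (1)--(4) follow from the properties of $M'$.
\end{proof}

\subsection{Frobenius}

Let $\wt M$ be the complex of free $D$-modules with basis $(\wt e_\alpha)$ and differential $\wt d$, as in \eqref{eq-tilde}. The rule $\wt e_\alpha\mapsto\varphi_{w_\alpha}(\iota e_\alpha)$ defines a map of complexes $\wt M\to\cC$. Up to homotopy it equals $\iota\circ\Phi$ for some map of complexes $\Phi\colon\wt M\to M$.

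\begin{lemma}\label{lem-Phi}
For $j\le p-2$, the entries of $\wt d^{\,j}$ lie in $\fm_D$, and $\Phi^j$ is an isomorphism.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem-unram} and Lemma~\ref{lem-model}(3).

Let $w\le p-2$. The kernel of the surjection $\rF^w\cC\to\gr^w\overline\cC$ is
\[
\rF^{w+1}\cC+\fm_D\rF^w\cC+\sum_{r=1}^w\rF^rD\cdot\rF^{w-r}\cC .
\]
By Lemma~\ref{lem-unram}, $\varphi_w$ sends this kernel into $\fm_D\cC$. So it induces a Frobenius-linear map of complexes $\psi_w\colon\gr^w\overline\cC\to\overline\cC$.

On each $U_\sigma$, the source of $\psi_w$ has cohomology $\Omega^w(U_{\sigma,k})$, placed in degree $w$. There $\psi_w$ is given by
\[
a\,dt_{1}\wedge\dots\wedge dt_{w}\longmapsto a^p\,t_{1}^{p-1}dt_{1}\wedge\dots\wedge t_{w}^{p-1}dt_{w}
\]
for any $w$ of the coordinates. This is the inverse Cartier isomorphism. Hence $\sum_{w\le p-2}\psi_w$ is bijective on $\rH^j$ for $j\le p-2$.

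The $\wt e_\alpha$ of degree $j$ are cocycles modulo $\fm_D$. By Lemma~\ref{lem-model}(2), $\Phi$ takes them to a basis of $\rH^j(M\otimes k)$. Thus $\Phi^j\otimes k$ is injective. Its source and target have the same dimension, so $\Phi^j$ is invertible.
\end{proof}

\begin{proposition}\label{prop-split}
The filtered complex $M$ is a direct sum of a complex in degrees $\ge p-1$ and of complexes of the following two kinds, with $j\le p-2$:
\begin{enumerate}
\item $De$, placed in degree $j$;
\item $De\xrightarrow{p^a}De'$, placed in degrees $j$ and $j+1$, where $a\ge1$ and $e,e'$ have the same weight.
\end{enumerate}
\end{proposition}

\begin{proof}
For $j\le p-2$ we have $d^j=\Phi^{j+1}\wt d^{\,j}(\Phi^j)^{-1}$. Hence $\Min_s(d^j)\subset\Min_s(\wt d^{\,j})$ for all $s$, and $\Min_1(d^j)\subset\fm_D$.

Apply Theorem~\ref{thm-diagonal} to $d^0$. Since $D$ is $p$-torsion free, $d^1$ kills the basis vectors $e'_\alpha$ with $\alpha\le r$. Deleting these zero columns does not change the ideals of minors of $d^1$ or $\wt d^{\,1}$. So we may apply Theorem~\ref{thm-diagonal} to the rest of $d^1$, and continue in this way up to $d^{p-2}$.
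\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(1) and (2)]
Part (2) follows from Proposition~\ref{prop-split} and Lemma~\ref{lem-model}(4).

For (1), use the bases of Proposition~\ref{prop-split}. Together with Lemma~\ref{lem-model}(1), the proposition shows that $\rH^i_\cris(X_n/D_n)$ is a filtered module of the required shape. It remains to check condition (2) of Definition~\ref{def-FL}.

The elements of $M^i$ which are cocycles modulo $p^n$ form a free submodule $L$, with a basis of the form $(p^{n_\alpha}e_\alpha)$. In our bases $\wt d^{\,i}=d^i$, so the corresponding submodule $\wt L\subset\wt M^i$ has basis $(p^{n_\alpha}\wt e_\alpha)$. The map $\Phi^i\colon\wt L\to L$ has determinant $\det\Phi^i$, and is therefore bijective. Hence the classes $\varphi_{w_\alpha}[p^{n_\alpha}e_\alpha]$ generate $\rH^i_\cris(X_n/D_n)$.
\end{proof}

\section{Comparison with \'etale cohomology}\label{sec-etale}

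\subsection{Prismatic cohomology at a point}

Let $C$ be a completed algebraic closure of $W[\frac1p]$. Choose any local $W$-algebra map $R\to\cO_C$, sending $x$ to $a$, and put $Y=X\times_R\cO_C$. Let $\Ainf=W(\cO_C^\flat)$ and $\xi=p+[\varpi]$. Let $\Delta$ be the prismatic complex of the $p$-adic completion $\widehat Y$ relative to $(\Ainf,(\xi))$.

We use the following facts (\cite[Thm.~1.8]{BMS}, \cite[Thms.~1.8, 15.3, 17.2]{BS}).
\begin{enumerate}
\item[(P1)] The sheaves $\mathcal H^q(\Delta/\xi)$ are isomorphic to $\Omega^q_{\widehat Y}$. The complex $R\Gamma(\widehat Y,\Delta)$ is perfect. We represent it by a minimal finite free complex $(\cK,\partial)$.
\item[(P2)] The Frobenius $\varphi^*\Delta\to\Delta$ identifies $\varphi^*\Delta$ with $L\eta_\xi\Delta$.
\item[(P3)] $\varphi^*\cK\otimes A_\cris\simeq R\Gamma_\cris(Y_1/A_\cris)$.
\item[(P4)] $\cK\otimes W(C^\flat)\simeq R\Gamma_\et(Y_C,\Z_p)\otimes_{\Z_p}W(C^\flat)$.
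\end{enumerate}
Write $\overline\cK=\cK/p$. This is a complex over the valuation ring $\cO_C^\flat$.

\begin{lemma}\label{lem-height}
The cokernel of $\varphi\colon\rH^j(\varphi^*\overline\cK)\to\rH^j(\overline\cK)$ is killed by $\varpi^j$. Every nonzero elementary divisor of $\partial^j\bmod p$ has valuation at most $\frac j{p-1}$.
\end{lemma}

\begin{proof}
By (P1), we can represent $\Delta/p$ by a complex $\cF$ of $\varpi$-torsion free sheaves in degrees $\ge0$. The sheaves $\mathcal H^q(\Delta/\xi)$ are $p$-torsion free, so $L\eta_\xi$ commutes with reduction modulo $p$ here \cite[Lem.~5.16]{Bh}. By (P2), Frobenius is therefore the inclusion $\eta\cF\subset\cF$, where
\[
(\eta\cF)^q=\{y\in\varpi^q\cF^q:dy\in\varpi^{q+1}\cF^{q+1}\}.
\]

Put $\mathcal N=\eta\cF\cap\varpi^j\cF$. The complex $\varpi^j\cF/\mathcal N$ vanishes in degrees $<j$, and its differential in degree $j$ is injective. So the map
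\[
\rH^q(\widehat Y,\mathcal N)\to\rH^q(\widehat Y,\varpi^j\cF)\cong\rH^q(\overline\cK)
\]
is bijective for $q=j$ and injective for $q=j+1$. The case $q=j$ gives the first assertion.

Suppose $\partial^j\bmod p$ is nonzero, and let $\lambda$ be the largest valuation of a nonzero elementary divisor. The annihilators of the torsion submodules of $\rH^{j+1}(\overline\cK)$ and $\rH^{j+1}(\varphi^*\overline\cK)$ have valuations $\lambda$ and $p\lambda$. Since $\varpi^j\eta\cF\subset\mathcal N\subset\eta\cF$, multiplication by $\varpi^j$ on $\rH^{j+1}(\varphi^*\overline\cK)$ factors through a submodule of $\rH^{j+1}(\overline\cK)$. Hence $p\lambda\le j+\lambda$.
\end{proof}

\subsection{Proof of the main theorem}

Choose $a^\flat$ with $(a^\flat)^\sharp=a$. The map $x\mapsto[a^\flat]$ extends to $D\to A_\cris$. By (P3) and crystalline base change, $\varphi^*\cK\otimes A_\cris\simeq M\otimes_DA_\cris$.

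The first of these complexes is minimal over the local ring $A_\cris$. By Proposition~\ref{prop-split}, the second differs from it only by a contractible summand in degrees $\ge p-1$. So for $j\le p-2$, the modules $\cK^j$ and $M^j$ have the same rank, and
\begin{equation}\label{eq-compare}
\Min_s(\varphi(\partial^j))A_\cris=\Min_s(d^j)A_\cris\quad\text{for all }s.
\end{equation}
The right side is zero or is generated by a power of $p$.

\begin{proposition}\label{prop-Ainf}
For $j\le p-2$, the matrix $\partial^j$ is equivalent over $\Ainf$ to a diagonal matrix whose nonzero entries are powers of $p$.
\end{proposition}

\begin{proof}
Suppose that $\partial^j=\partial_0\oplus p^n\partial'$ in some bases, with $\partial_0$ as in \eqref{eq-minors}. If $\partial'$ has a unit entry, we can enlarge $\partial_0$. As in the proof of Theorem~\ref{thm-diagonal}, it suffices to show that otherwise $\partial'\equiv0\bmod p$.

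So assume that $\partial'$ has no unit entry. By \eqref{eq-minors} and \eqref{eq-compare}, the proper ideal $\Min_1(\varphi(\partial'))A_\cris$ is zero or is generated by a power of $p$. The kernel of $\cO_C^\flat\to A_\cris/p$ is $(\varpi^p)$. Hence
\begin{equation}\label{eq-small}
\partial'\equiv0\bmod(p,[\varpi]).
\end{equation}

If $n=0$, then $\partial'=\partial^j$ by minimality. As $\frac j{p-1}<1$, Lemma~\ref{lem-height} and \eqref{eq-small} give $\partial^j\equiv0\bmod p$. This holds for every $j\le p-2$, so $\overline\cK^j=\rH^j(\overline\cK)$ in these degrees.

Now let $n\ge1$. Represent Frobenius by a map of complexes $\varphi^*\cK\to\cK$, with block matrices $\Theta$ and $\Xi$ in degrees $j$ and $j+1$. The identity $\partial^j\Theta=\Xi\,\varphi(\partial^j)$ gives
\[
\Theta_{12}=(p^n\partial_0^{-1})\,\Xi_{12}\,\varphi(\partial'),\qquad\partial'\,\Theta_{22}=\Xi_{22}\,\varphi(\partial').
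\]
Reduce modulo $p$, and suppose that $\partial'\ne0$. Let $\lambda$ be the least valuation of an entry of $\partial'$. Then $\lambda\ge1$ by \eqref{eq-small}.

By Lemma~\ref{lem-height}, there is a matrix $\Theta'$ over $\cO_C^\flat$ with $\Theta'\Theta=\varpi^j$. The entries of $\Theta_{12}$ have valuation $\ge p\lambda>j$. So $\Theta'_{22}\Theta_{22}=\varpi^j-\Theta'_{21}\Theta_{12}$ is $\varpi^j$ times an invertible matrix, and $\varpi^j\Theta_{22}^{-1}$ is integral. The second identity above now gives $j+\lambda\ge p\lambda$. Thus $\lambda\le\frac j{p-1}<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(3)]
By \eqref{eq-compare}, the diagonal forms of $\partial^j$ and $d^j$ have the same nonzero entries for $j\le p-2$. For a complex of finite free modules over a discrete valuation ring with uniformizer $p$, the $i$-th cohomology modulo $p^n$ is determined by the rank in degree $i$ and the elementary divisors of the two adjacent differentials.

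Apply this to $\cK\otimes W(C^\flat)$ and to $M\otimes_DW\simeq R\Gamma_\cris(X_k/W)$. By (P4),
\[
\rH^i_\cris(X_k/W_n)\cong\rH^i_\et(Y_C,\Z/p^n)\otimes_{\Z_p}W .
\]
Since $\Spec R[\frac1p]$ is connected, $\rH^i_\et(Y_C,\Z/p^n)\cong T$ by smooth and proper base change. Finally, Proposition~\ref{prop-split} shows that $\rH^i(M\otimes_DR_n)$ and $\rH^i(M\otimes_DW_n)$ are direct sums of modules $R/p^a$ and $W/p^a$ with the same exponents.
\end{proof}

\section{Applications}\label{sec-app}

\subsection{Cohomological defects}

\begin{proof}[Proof of Corollary~\ref{cor-defect}]
The first assertion is Theorem~\ref{thm-main}(3).

For the second, apply \S\ref{sec-etale} to $R\to\cO_K\to\cO_C$. Diagonalize $\partial^0,\dots,\partial^{p-2}$ in turn, as in Proposition~\ref{prop-split}. Then $\cK$ is a direct sum of shifts of $\Ainf$ and of $\Ainf\xrightarrow{p^a}\Ainf$, and of a finite free complex in degrees $\ge p-1$. So $\rH^j(\cK/p^n)$ has no $[\varpi]$-torsion for $j\le p-1$.

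By faithfully flat base change from the Breuil--Kisin prism $W[\![u]\!]$, the Breuil--Kisin cohomology of $Y$ modulo $p^n$ has no $u$-torsion in these degrees. By \cite[Thm.~1.9]{LL1}, for $i\le p-2$ the absence of $u$-torsion in degrees $i$ and $i+1$ implies that $\rH^i_\cris(Y_n/S_n)$ is a Breuil module with associated representation $\rH^i_\et(Y_{\overline K},\Z/p^n)(i)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-hyp}]
Since $R$ is not regular, $F$ lies in the square of the maximal ideal of $A$. Hence $F(0)\in p^2W$, and Theorem~\ref{thm-main} applies. An order $W[\alpha]\subsetneq\cO_K$ is a domain of the form $W[\![x]\!]/(F)$, and it is not regular because it is not normal.
\end{proof}

\subsection{Torsion sections}

\begin{lemma}\label{lem-example}
Let $R$ be any $p$-torsion free complete noetherian local ring with residue field $k$. Let $G$ be a finite flat commutative group scheme over $R$. Suppose that $s\in G(R)$ is killed by $p$, is zero in $G(k)$, and is nonzero at a geometric point $\bar\eta$ of $\Spec R[\frac1p]$. Then there is a smooth projective $R$-scheme $X$ with
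\[
\dim_k\rH^1_\dR(X_k)>\dim_{\mathbb F_p}\rH^1_\et(X_{\bar\eta},\Z/p).
\]
\end{lemma}

\begin{proof}
Embed $G$ in a projective abelian scheme $\mathcal A$ over $R$ \cite[Thm.~3.1.1]{BBM}, and let $g$ be its relative dimension. Let $\Gamma=\Z/p$ act on $\mathcal A$ through translation by $s$. The Godeaux--Serre construction gives a smooth complete intersection surface $Z$ over $W$ with a free action of $\Gamma$ (see \cite[\S2.2]{BMS}; for finite $k$, use the Bertini theorem of \cite{Po}). Put $X=(Z_R\times_R\mathcal A)/\Gamma$.

The special fiber is $(Z_k/\Gamma)\times\mathcal A_k$. The cover $Z_k\to Z_k/\Gamma$ gives a nonzero class in $\rH^1_\dR(Z_k/\Gamma)$. Hence $\dim\rH^1_\dR(X_k)\ge2g+1$.

On the other hand, $X_{\bar\eta}$ is a fiber bundle over the abelian variety $\mathcal A_{\bar\eta}/\Gamma$, with simply connected fiber $Z_{\bar\eta}$. So $\dim\rH^1_\et(X_{\bar\eta},\Z/p)=2g$.
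\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-sections}]
The kernel consists of the points of the connected part of $G$, so it is a $p$-group. An element of order $p$ in it is nonzero at some $\bar\eta$, because $R\subset R[\frac1p]$ and $G$ is \'etale over $R[\frac1p]$. Lemma~\ref{lem-example} would then contradict Theorem~\ref{thm-main}(3).
\end{proof}

\subsection{Necessity of the hypotheses}\label{subsec-examples}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
In each case we give $R$, $G$ and $s$ as in Lemma~\ref{lem-example}.

(a) Take $R=W[\zeta_p]$, $G=\mu_p$ and $s=\zeta_p$. This ring is a regular domain, but $p\in\fm^2$.

(b) Take $R=W[t]/(t^p-1)$, $G=\mu_p$ and $s=t$. This ring is an unramified complete intersection, but $\Spec R[\frac1p]$ has two points.

(c) Put $q=p^{p+1}$. By \cite[Cor.~1.5.1]{Ra}, there is an $\mathbb F_q$-vector space scheme $G$ over $W$ with equations
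\[
s_0^p=s_1,\qquad s_j^p=p\,s_{j+1}\quad(1\le j\le p),
\]
where $s_{p+1}=s_0$. It is connected. A nonzero point $s=(s_j)$ in characteristic $0$ satisfies
\[
s_0^{q-1}=p^{1+p+\dots+p^{p-1}},\qquad\prod_js_j^{p-1}=p^p .
\]
The exponent $1+p+\dots+p^{p-1}$ divides $p^p-1$ and is congruent to $1$ modulo $p-1$. Since $\gcd(p^p-1,q-1)=p-1$, it is prime to $q-1$. Hence $R=W[s_0,\dots,s_p]$ is a local domain, free of rank $q-1$ over $W$. In particular it is Cohen--Macaulay.

Call a monomial in the $s_j$ \emph{reduced} if all its exponents are $\le p-1$. The $q-1$ reduced monomials other than $\prod_js_j^{p-1}$ span $R$, so they form a basis. The equations of $G$ rewrite each nonconstant monomial as a power of $p$ times a nonconstant reduced monomial. Therefore the ideal $(s_0,\dots,s_p)$ is spanned over $W$ by $p^p$ and the nonconstant basis elements. It follows that $R/(s_0,\dots,s_p)=W/p^p$, and so $p\notin\fm^2$.

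The point $s\in G(R)$ satisfies the hypotheses of Lemma~\ref{lem-example}.
\end{proof}

\end{document}
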